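\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\hY}{\hat Y}
\newcommand{\ee}{\mathbf e}
\newcommand{\pf}[1]{\noindent{\it Proof of #1:}\ }
\newcommand{\QED}{\ Q.E.D.\par\bigskip}

\begin{document}

\begin{center}
{\Large\bf THE K\"AHLER-RICCI FLOW ON CYCLIC COVERS\\[4pt] OF HOMOGENEOUS SPACES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every smooth Fano cyclic cover of a rational homogeneous space,
branched along a divisor proportional to the anticanonical class, admits a
K\"ahler-Einstein metric. The K\"ahler-Ricci flow on such a cover therefore
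converges exponentially fast. No genericity, symmetry or large degree is assumed.
The main step is a Moser-Trudinger inequality with a pole along an arbitrary
smooth hypersurface. It follows from a lower bound for a Bergman function and a
uniform bound for oscillatory integrals.
\end{abstract}

\section{Introduction}

Let $M$ be a compact K\"ahler manifold with $c_1(M)>0$. The K\"ahler-Ricci flow
\begin{equation}\label{flow}
\dot g_{\bar kj}=-R_{\bar kj}+g_{\bar kj}
\end{equation}
preserves the anticanonical class, and its fixed points are the K\"ahler-Einstein
metrics. Phong, Song, Sturm and Weinkove \cite{PSSW1,PSSW2} characterized the
convergence of this flow, and of its modification by a holomorphic vector field,
by two conditions. These are a lower bound $(A)$ for the Mabuchi energy and a
uniform spectral gap $(S)$ for $\bar\partial$ on vector fields. They expected
convergence to be governed by algebraic stability, and this is now known: $M$ is
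K\"ahler-Einstein if and only if it is K-polystable \cite{CDS,T}.

These criteria do not by themselves say on which manifolds the flow converges.
Both involve infinitely many tests, and they are hard to verify for
{\it every} member of a classical family (see the problem list \cite{XZ}). The
difficulty is greatest when the Fano index is large. The purpose of this paper is
to settle the question for cyclic covers of rational homogeneous spaces.

\medskip

Throughout, $Y=G/P$ is a rational homogeneous space of dimension $n$, and $H$ is
an ample line bundle on $Y$ with $-K_Y=rH$ for an integer $r$. We fix a section
$F\in H^0(Y,dH)$, $d\geq2$, whose zero divisor $D$ is smooth. By a cyclic cover of
degree $q\geq 2$ branched along $D$ we mean the manifold $\{y^q=F\}$ in the total
space of $(d/q)H$, where $q$ divides $d$. If $b_2(Y)=1$, as for quadrics,
Grassmannians and spinor varieties, every divisor is proportional to $K_Y$, so this
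includes all simple cyclic covers of $Y$ with smooth branch locus. Our main result is:

\begin{theorem}\label{covers}
Let $M\to Y$ be a cyclic cover branched along $D$, and assume that $c_1(M)>0$.
Then $M$ admits a K\"ahler-Einstein metric. For every initial metric in the
anticanonical class, the flow (\ref{flow}) converges exponentially fast in
$C^\infty$, and the conditions $(A)$ and $(S)$ hold.
\end{theorem}

For example, the double cover of any Grassmannian branched along any smooth quadric
section is K\"ahler-Einstein.

For $d\geq r$ the existence of the metric is due to Dervan \cite{Der} (see also
\cite{AGP,LS}). In that range a multiple of $D$ makes $Y$ log Calabi-Yau, and one
can interpolate. The new range is $d<r$. There, to our knowledge, earlier results
treat general or symmetric branch divisors and small dimensions \cite{AGP,LW,CDG},
or assume that $D$ is itself K-semistable \cite{LZ}. The last assumption is hard to
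check even for $Y=\PP^n$. The literature covers hypersurfaces of small index
\cite{AZ} and, in \cite{LiuXu}, those with $d\le4$ or $\dim D\le 2d$. For double
covers of ${\rm Gr}(2,5)$ branched along a quadric section, the general member was
treated in \cite{LW}, and the case of all members is part of a problem posed in
\cite{XZ}.

\medskip

Theorem \ref{covers} follows from a result on metrics with cone singularities. Set
\begin{equation}\label{cstar}
c_*=\frac{r(d-1)}{d(r-1)}\quad\hbox{if }d<r,\qquad\qquad
c_*=\frac rd\quad\hbox{if }d\geq r .
\end{equation}
Note that $1-1/d<c_*<1$ when $d<r$.

\begin{theorem}\label{pairs}
The pair $(Y,cD)$ is K-semistable for $0\le c<c_*$, and also for $c=c_*$ if $d<r$.
Unless $D$ is a quadric in $Y=\PP^n$, the pair is K-stable for $0<c<c_*$, and $Y$
then admits a K\"ahler-Einstein metric with cone angle $2\pi(1-c)$ along $D$.
\end{theorem}

The constant $c_*$ is optimal for $Y=\PP^n$ (see Section \S\ref{remarks}). The
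analytic statement behind Theorem \ref{pairs} is the following Moser-Trudinger
inequality. Here $E$ is the Monge-Amp\`ere energy, normalized by $E(\phi+1)=E(\phi)+1$.

\begin{theorem}\label{MT}
Assume that $d<r$ and $0\le c<c_*$. Then there is a constant $C$ such that every
bounded plurisubharmonic metric $\phi$ on $H$ satisfies
\begin{equation}\label{MTpair}
\log\int_Y|F|^{-2c}\,e^{-(r-cd)\phi}\ \le\ -(r-cd)\,E(\phi)+C .
\end{equation}
\end{theorem}

The proof reduces this infinite-dimensional problem to a question about Hermitian
norms on the single space $H^0(Y,(d-1)H)$. That question is answered by Fourier
analysis on the affine cone $\hY$ over $(Y,H)$. The cone carries a natural
$G$-invariant measure $\mu$, and sections of powers of $H$ are functions on it. Write
$\ee(w)=\exp(2i\,{\rm Re}\,w)$, and consider the oscillatory integral
\begin{equation}
I(h)=\int_{\hY}\ee(h)\,d\mu ,
\end{equation}
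defined with a smooth cut-off at infinity.

\begin{theorem}\label{osc}
Assume that $d<r$. Then for every $g\in H^0(Y,(d-1)H)$,
\begin{equation}
|I(F+g)|\ \le\ |I(F)| .
\end{equation}
\end{theorem}

The point is that $g$ may be arbitrarily large and arbitrarily degenerate. Theorem
\ref{osc} is a complex analogue of Deligne's bound for exponential sums with a smooth
leading form \cite[Th\'eor\`eme 8.4]{Del2}, and we use it as one uses a minor arc
estimate in the circle method. It is also related to the semicontinuity of the
spectrum \cite{V}. Its proof uses Griffiths' reduction of pole order \cite{Gr} and
the Hodge-Riemann relations. Hodge-theoretic positivity has been applied before to
complex powers $|h|^{2s}$, see \cite{Ba,DY}. The reduction to finite dimensions
adapts the degeneration method of Berndtsson and Lempert \cite{BL}, and the passage
from semistability to stability is the interpolation argument of Li and Sun \cite{LS}.

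\medskip

The paper is organized as follows. Section \S\ref{back} fixes notation and states
the results that we quote. Section \S\ref{berg} contains the estimate for the Bergman
function. Theorems \ref{osc}, \ref{MT}, \ref{pairs} and \ref{covers} are proved, in
this order, in Sections \S\ref{P4}--\S\ref{P1}. Section \S\ref{remarks} discusses
what remains open.

\section{The affine cone, the energy and K-stability}\label{back}

\subsection{The affine cone}

We take $G$ to be the universal cover of ${\rm Aut}^0(Y)$, which is semisimple. Let
$R_j=H^0(Y,jH)$ and $R=\bigoplus_jR_j$. Then $V=R_1^*$ is an irreducible representation
of $G$, and $\hY={\rm Spec}\,R\subset V$ is the cone of highest weight vectors. Put
$\hY^*=\hY\setminus\{0\}$. We use the following standard facts.

\begin{itemize}
\item The bundle $H$ is very ample, and $R$ is a Koszul algebra \cite[\S3.5]{BK}.
\item $H^i(Y,jH)=0$ for $0<i<n$ and all $j$, and $H^{i,j}(Y)=0$ for $i\neq j$.
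\item $r\le n+1$, with equality only for $(Y,H)=(\PP^n,\cO(1))$.
\end{itemize}

Since $-K_Y=rH$, there is a nowhere vanishing $G$-invariant holomorphic $(n+1)$-form
$\Omega$ on $\hY^*$, homogeneous of degree $r$. We set
$d\mu=i^{(n+1)^2}\Omega\wedge\bar\Omega$. By Euler's identity, the smoothness of $D$
means that $dF$ vanishes nowhere on $\hY^*$.

A metric on $H$ is a function $\phi$ on $\hY^*$ with
$\phi(\lambda x)=\phi(x)+\log|\lambda|^2$. Our reference metric is $\phi_0=\log|x|^2$,
where the norm on $V$ is invariant under a maximal compact subgroup of $G$. Its
curvature form is K\"ahler-Einstein. We call $\phi$ bounded if $\phi-\phi_0$ is bounded.

A function $\Psi\geq0$ on $\hY^*$ with $\Psi(\lambda x)=|\lambda|^{-2r}\Psi(x)$ is the
same thing as a density on $Y$. Its integral is characterized by
\begin{equation}\label{polar}
\int_{\hY}\Psi\,\chi(\phi)\,d\mu=\int_Y\Psi\ \cdot\int_{\R}\chi ,
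\end{equation}
for any continuous metric $\phi$ and any function $\chi\geq0$. We scale $\Omega$ so
that $\int_Ye^{-r\phi_0}=1$.

\subsection{The energy}

Let $\omega_\phi$ be the curvature form of $\phi$. The energy is
\[
E(\phi)=\frac1{(n+1)\int_Y\omega_{\phi_0}^n}\sum_{j=0}^n\int_Y(\phi-\phi_0)\,
\omega_\phi^j\wedge\omega_{\phi_0}^{n-j}.
\]
For $a\in G$, the difference $E(\phi\circ a)-E(\phi)$ does not depend on $\phi$ and is
additive in $a$. It vanishes, since $G$ is semisimple. Let $\Delta\subset\C$ be the unit
disc. We need three known results.

\begin{theorem}\label{known}
\begin{enumerate}
\item[(i)] {\rm(\cite{DT,B2})} Every bounded plurisubharmonic metric $\phi$ on $H$
satisfies $\int_Ye^{-r\phi}\le e^{-rE(\phi)}$.
\item[(ii)] {\rm(\cite{Ch,BBGZ,Be})} Let $\phi_s$, $|s|=1$, be a smooth family of
positively curved metrics on $H$. It extends to a family of metrics $\Phi_s$ which is
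continuous on $\bar\Delta\times\hY^*$ and plurisubharmonic on $\Delta\times\hY^*$, and
for which $E(\Phi_s)$ is harmonic in $s$.
\item[(iii)] {\rm(\cite{B1})} Let $\psi_s$ be a family of metrics on $(r+k)H$ which is
continuous and plurisubharmonic on $\Delta\times\hY^*$. Give $R_k$ the norms
$\|g\|_s^2=\int_Y|g|^2e^{-\psi_s}$. Then the logarithm of the dual norm of any fixed
nonzero linear functional on $R_k$ is subharmonic in $s$.
\end{enumerate}
\end{theorem}

In (ii), $\Phi$ is the solution of the homogeneous Monge-Amp\`ere equation. Part (iii)
is proved in \cite{B1} for smooth weights. Continuous weights follow by convolution in
$s$ and over $G$.

\subsection{K-stability}

For a divisorial valuation $v$ on $Y$, let $A(v)$ be its log discrepancy. Let $S(v)$ be
the limit as $j\to\infty$ of the average of $v(f)/j$ over a basis of $R_j$ adapted to
$v$. Set
\begin{equation}\label{beta}
\beta_c(v)=A(v)-c\,v(F)-(r-cd)\,S(v).
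\end{equation}

\begin{theorem}\label{Kknown}
Let $0\le c<\min(1,r/d)$.
\begin{enumerate}
\item[(i)] {\rm(\cite{Fu,Li,BX})} The pair $(Y,cD)$ is K-semistable if and only if
$\beta_c(v)\geq0$ for all $v$, and K-stable if and only if $\beta_c(v)>0$ for all $v$.
\item[(ii)] {\rm(\cite{Be})} The inequality (\ref{MTpair}) implies that $(Y,cD)$ is
K-semistable.
\item[(iii)] {\rm(\cite{Be,BX})} The manifold $Y$ is K-polystable, and hence every $v$
with $\beta_0(v)=0$ is induced by a nontrivial one-parameter subgroup of $G$.
\item[(iv)] {\rm(\cite{LXZ,GP})} If $(Y,cD)$ is K-stable, there is a bounded
plurisubharmonic metric $\phi$ with
$\omega_\phi^n={\rm const}\cdot|F|^{-2c}e^{-(r-cd)\phi}$. It has cone angle $2\pi(1-c)$
along $D$.
\end{enumerate}
\end{theorem}

\section{Estimates for the Bergman function}\label{berg}

From now on we write
\begin{equation}
k=d-1,\qquad\gamma=r/d .
\end{equation}
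Let $\phi$ be a smooth positively curved metric on $H$. Since $D$ is smooth and $k/d<1$,
the formula
\begin{equation}\label{norm}
\|g\|^2=\int_Y|g|^2\,|F|^{-2k/d}\,e^{-r\phi}
\end{equation}
defines a Hermitian norm on $R_k$. Its Bergman function is $N=\sum_i|g_i|^2$, where
$(g_i)$ is an orthonormal basis. Thus $N(p)$ is the squared norm of the functional
$g\mapsto g(p)$.

\begin{proposition}\label{bergman}
On all of $\hY$ we have $N\geq e^{rE(\phi)}\,|F|^{2k/d}$.
\end{proposition}

\pf{Proposition \ref{bergman}}
Fix $p\in\hY^*$ with $F(p)\neq0$. It is an extremal weight vector for some maximal torus
of $G$. So there is a one-parameter subgroup of $G$ whose lowest weight space in $V$ is
$\C p$. Multiplying it by scalars, we obtain a linear $\C^*$ action $\lambda_s$ on $V$
which preserves $\hY$ and satisfies
\[
\lambda_sp=p,\qquad\lim_{s\to0}\lambda_sx=\ell(x)\,p ,
\]
for some $\ell\in R_1$ with $\ell(p)=1$. Then $F_s=F\circ\lambda_s$ is a polynomial in
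$s$, and $F_0=F(p)\,\ell^d$.

For $|s|=1$ the map $\lambda_s$ preserves both $\mu$ and $E$. Let $\Phi_s$ be the
extension of $\phi\circ\lambda_s$ given by Theorem \ref{known} (ii). The harmonic function
$E(\Phi_s)$ is constant on the boundary, so $E(\Phi_0)=E(\phi)$. For $\varepsilon>0$ put
\[
\psi_s=r\Phi_s+\frac kd\log\big(|F_s|^2+\varepsilon e^{d\Phi_s}\big).
\]
This is a continuous plurisubharmonic family of metrics on $(r+k)H$. Let $N_s(p)$ be the
squared norm of evaluation at $p$, with respect to the norm $\|\cdot\|_s$ defined by
$\psi_s$. It is continuous on $\bar\Delta$, and $\log N_s(p)$ is subharmonic by Theorem
\ref{known} (iii).

For $|s|=1$ we have $\psi_s=\psi_1\circ\lambda_s$. Since $\lambda_s$ fixes $p$, it follows
that $N_s(p)=N_1(p)$. The maximum principle gives $N_1(p)\geq N_0(p)$. At $s=0$ the section
$\ell^k$ cancels the pole of the weight, and Theorem \ref{known} (i) gives
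\[
\|\ell^k\|_0^2\le|F(p)|^{-2k/d}\int_Ye^{-r\Phi_0}\le|F(p)|^{-2k/d}\,e^{-rE(\phi)} .
\]
As $\ell^k(p)=1$, we obtain $N_1(p)\geq e^{rE(\phi)}|F(p)|^{2k/d}$. When
$\varepsilon\to0$ the norm $\|\cdot\|_1$ converges to (\ref{norm}), so $N_1(p)\to N(p)$.
\QED

\section{Proof of Theorem \ref{osc}}\label{P4}

If $r=n+1$ and $d=2$, then $F$ is a nondegenerate quadratic form on $\C^{n+1}$, and the
theorem follows by completing the square. In all other cases
\begin{equation}\label{half}
\gamma<\frac{n+1}2 ,
\end{equation}
and we assume this for the rest of the section. Put $h=F+g$. We shall show that the
function
\begin{equation}
J(\lambda)=|\lambda|^{2\gamma}\,I(\lambda h),\qquad\lambda\in\C^*,
\end{equation}
is a constant multiple of the Fourier transform of a positive measure.

\subsection{Elementary estimates}

Fix a smooth function $\rho:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on
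$[2,\infty)$. For $t>0$ set
\[
I_t(\lambda h)=\int_{\hY}\rho(|x|/t)\,\ee(\lambda h)\,d\mu .
\]
Then $|I_t|\le Ct^{2r}$. After rescaling,
\begin{equation}\label{shell}
t\,\partial_tI_t(\lambda h)=-t^{2r}\int_{\hY}|x|\,\rho'(|x|)\,
\ee\big(\lambda t^d(F+t^{-1}g)\big)\,d\mu .
\end{equation}
This integral is over the compact set $\{1\le|x|\le2\}$, where $dF\neq0$. Integration by
parts gives, for every $L$,
\begin{equation}\label{nonstat}
|t\,\partial_tI_t(\lambda h)|\le C_L\,t^{2r}(1+|\lambda|t^d)^{-L}
\qquad\hbox{for }t\geq C_1|g| ,
\end{equation}
where $|g|$ is a fixed norm on $R_k$ and the constants do not depend on $g$. So for
$\lambda\neq0$ the limit $I(\lambda h)=\lim_{t\to\infty}I_t(\lambda h)$ exists and is
continuous in $(\lambda,g)$. Moreover
\begin{equation}\label{crude}
|I_t(\lambda h)|\le C\big(|g|^{2r}+|\lambda|^{-2\gamma}\big)\qquad\hbox{for all }t .
\end{equation}
The substitution $x\mapsto\lambda^{-1/d}x$ gives
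\begin{equation}\label{scale}
J(\lambda)=I(F+\lambda^{1/d}g).
\end{equation}
Hence $J$ extends continuously to $\C$, with $J(0)=I(F)$ and $J(1)=I(F+g)$.

By continuity it suffices to prove the theorem for general $g$. The map $g\mapsto dg(x)$
is onto the cotangent space at each $x\in\hY^*$. By the theorems of Bertini and Sard, we
may therefore assume that $dg$ vanishes nowhere on $\hY^*$, and that all critical points
of $h$ on $\hY^*$ are nondegenerate. There are none near the vertex, where $dg$ dominates,
and none near infinity, where $dF$ dominates. Let $\Sigma\subset\C$ be the finite set
consisting of $0$ and the critical values of $h$.

\begin{lemma}\label{decay}
$J(\lambda)\to0$ as $\lambda\to\infty$.
\end{lemma}

\pf{Lemma \ref{decay}}
The phase in (\ref{shell}) is also $\lambda t^k(g+tF)$. So for $t$ below some $t_0>0$, the
right hand side of (\ref{shell}) is bounded by $C_Lt^{2r}(1+|\lambda|t^k)^{-L}$. This gives
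$I_{t_0}(\lambda h)=O(|\lambda|^{-2r/k})$. For a large fixed $t_1$, stationary phase gives
$I_{t_1}-I_{t_0}=O(|\lambda|^{-n-1})$, and $I-I_{t_1}$ decays rapidly by (\ref{nonstat}).
Both $2r/k$ and $n+1$ exceed $2\gamma$.
\QED

\subsection{A vanishing lemma}

Let $Z$ be the blow-up of the projective cone ${\rm Proj}\,R[z]$ at its vertex. It is a
$\PP^1$-bundle over $Y$, of dimension $m=n+1$. Let $Y_0\cong Y$ be the exceptional divisor,
whose normal bundle is $H^{-1}$. We write $\cO(1)$ for the pull-back of the hyperplane
bundle, which is trivial near $Y_0$. The form $\Omega$ extends holomorphically across $Y_0$
and has a pole of order $r+1$ along $\{z=0\}$.

Fix $u\in\C\setminus\Sigma$. The section
\[
f=F+zg-uz^d\in H^0(Z,\cO(d))
\]
defines the closure $X$ of $\{h=u\}$. This divisor is smooth, disjoint from $Y_0$, and
transverse to $\{z=0\}$. Define integers $p$ and $a$ by
\begin{equation}
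p=\lceil\gamma\rceil,\qquad a=pd-r\in\{0,\dots,d-1\}.
\end{equation}

\begin{lemma}\label{vanish}
For $0\le j<p$ we have $H^j\big(Z,\Omega_Z^{m-j}(\log X)\otimes\cO(-a)\big)=0$.
\end{lemma}

\pf{Lemma \ref{vanish}}
Since $j<\gamma$, we have $2j<r$, and (\ref{half}) gives $2j<n+1$ and $j\le n-1$. It suffices
to show that the $j$-th cohomology of the sheaf vanishes on $U=Z\setminus Y_0$, and that its
$j$-th cohomology with supports in $Y_0$ vanishes.

Let $\hat T$ be the bundle on $Y$ whose sections are the $\C^*$-invariant vector fields on
$\hY^*$. As $R$ is Koszul, the variables of homological degree $i$ in its minimal model have
internal degree $i+1$ \cite{Av,AP}. So the $i$-th term of the cotangent complex of $R$ is a sum
of copies of $R(-i-1)$. On the smooth locus $\hY^*$ this complex resolves the cotangent bundle.
Dualizing, we obtain an exact sequence
\begin{equation}\label{res}
0\to\hat T\to\cO_Y(1)^{b_0}\to\cO_Y(2)^{b_1}\to\cO_Y(3)^{b_2}\to\cdots ,
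\end{equation}
in which the first map is induced by the inclusion $\hY\subset V$.

\smallskip
{\it Cohomology on $U$.} We have $U=(\hY^*\times\C)/\C^*$, and $df$ vanishes nowhere on
$\hY^*\times\C$. By Euler's identity, $\mathcal T=T_U(-\log X)$ is the bundle of invariant
vector fields which annihilate $f$. It is therefore the kernel of the surjection
$df:\hat T\oplus\cO(1)\to\cO(d)$. Lifting $f$ to a polynomial on $V\times\C$ extends this map to
$\cO(1)^{b_0+1}$. By (\ref{res}), $\mathcal T$ has a right resolution
\[
0\to\mathcal T\to\cO(1)^{b_0+1}\to\cO(2)^{b_1}\oplus\cO(d)\to\cO(3)^{b_2}\to\cdots ,
\]
whose $i$-th term, counting from $i=0$, is a sum of bundles $\cO(b)$ with $b\le1+i(d-1)$.
Taking tensor powers, $\mathcal T^{\otimes j}$ has a right resolution whose $i$-th term is a sum
of bundles $\cO(b)$ with $b\le j+i(d-1)$.

Now $H^i(U,\cO(b))=\bigoplus_{l\le b}H^i(Y,lH)$. This vanishes if $0<i<n$, and also if $i=0$ and
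$b<0$. It follows that $H^j(U,\mathcal T^{\otimes j}(-l))=0$ whenever $l>dj$, and the same holds
for the direct summand $\wedge^j\mathcal T$. Since $K_U=\cO(-r-1)$,
\[
\Omega_U^{m-j}(\log X)\otimes\cO(-a)=\wedge^j\mathcal T\otimes\cO(-l),
\qquad l=r+1-d+a=(p-1)d+1 .
\]
Here $l>dj$, so the $j$-th cohomology on $U$ vanishes.

\smallskip
{\it Cohomology with supports in $Y_0$.} Near $Y_0$ our sheaf is $\Omega_Z^{m-j}$. Filter by the
order of the pole along $Y_0$, and use the conormal sequence. It then suffices to show that, for
all $i\geq1$,
\begin{equation}\label{two}
H^{j-1}\big(Y,\Omega_Y^{n-j}(1-i)\big)=0,\qquad
H^{j-1}\big(Y,\Omega_Y^{n+1-j}(-i)\big)=0 .
\end{equation}
The first group vanishes for $i\geq2$ by the Akizuki-Nakano theorem, and for $i=1$ because
$n-j\neq j-1$. For the second, use the exact sequence
\[
0\to\Omega_Y^{n+1-j}\to\wedge^j\hat T(-r)\to\Omega_Y^{n-j}\to0 .
\]
We have $H^{j-2}(Y,\Omega_Y^{n-j}(-i))=0$ by Akizuki-Nakano. The $(j-1)$-st term of the $j$-th
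tensor power of (\ref{res}) is a sum of copies of $\cO_Y(2j-1)$. As $2j<r$, this gives
$H^{j-1}(Y,\wedge^j\hat T(-r-i))=0$, and (\ref{two}) follows.
\QED

\subsection{The sign of a regularized integral}

The density $|h-u|^{-2\gamma-2}d\mu$ is smooth on $Z\setminus X$. Indeed $h-u=f/z^d$, and the
powers of $|z|$ combine to $|z|^{2d-2}$. Near a point of $X$ with local equation $w$, it is
$|w|^{-2\gamma-2}$ times a smooth density. Recall that
\begin{equation}\label{riesz}
T_\sigma(w)=\frac{|w|^{2\sigma-2\gamma-2}}{\Gamma(\sigma-\gamma)}
\end{equation}
extends to an entire family of tempered distributions on $\C$. Fix a smooth Hermitian norm on
$\cO(d)$. Then the function
\begin{equation}\label{Q}
\sigma\mapsto\frac1{\Gamma(\sigma-\gamma)}\int_Z\|f\|^{2\sigma}\,|h-u|^{-2\gamma-2}\,d\mu ,
\qquad{\rm Re}\,\sigma>\gamma ,
\end{equation}
extends to an entire function. Let $Q(u)$ be its value at $\sigma=0$.

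\begin{lemma}\label{sign}
There is a constant $\kappa\in\C^*$ such that $\kappa\,Q(u)\geq0$ for all
$u\in\C\setminus\Sigma$.
\end{lemma}

\pf{Lemma \ref{sign}}
If $a=0$ put $Z'=Z$. If $a>0$ let $Z'\to Z$ be the smooth cyclic cover $\{y^d=f\}$. In both cases
$\eta=(h-u)^{-\gamma-1}\Omega$ is a meromorphic $m$-form on $Z'$. The integral in (\ref{Q}) is a
fixed multiple of $\int_{Z'}\|f\|^{2\sigma}\eta\wedge\bar\eta$.

We first lower the order of the pole. Let $\mathcal A$ be the sheaf of algebras on $Z$ generated by
the smooth forms and $dw/w$. Let $\mathcal F^l\mathcal A$ consist of the forms of holomorphic degree
at least $l$. Locally, $\eta\in w^{-\gamma}\mathcal F^m\mathcal A$. Patch the local vector fields
$w\partial_w$ by a partition of unity to a smooth $(1,0)$ vector field $\xi$, supported near $X$. In
any chart $(w,w')$ near $X$ we have $\xi=w\partial_w+w\xi'$, where $\xi'$ is a smooth combination of
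$w\partial_w$ and the $\partial_{w'}$. By Cartan's formula, if
$\zeta\in w^{-b}\mathcal F^l\mathcal A$ is closed and $b\neq0$, then
\[
\zeta+b^{-1}d(\iota_\xi\zeta)\in w^{1-b}\mathcal F^{l-1}\mathcal A .
\]
Applying this for $b=\gamma,\gamma-1,\dots,\gamma-p+1$, we obtain
\begin{equation}\label{reduce}
\eta=\eta'+d\theta,\qquad\eta'\in w^{a/d}\mathcal F^{m-p}\mathcal A,\qquad
\theta\in w^{-\gamma}\mathcal A .
\end{equation}

For ${\rm Re}\,\sigma$ large, Stokes' theorem gives
\[
\int_{Z'}\|f\|^{2\sigma}(\eta\wedge\bar\eta-\eta'\wedge\bar\eta')
=-\sigma\int_{Z'}\|f\|^{2\sigma}\,d\log\|f\|^2\wedge
\big(\theta\wedge\bar\eta+(-1)^m\eta'\wedge\bar\theta\big).
\]
The last integrand descends to $Z$. Locally it is a sum of terms
$|w|^{2\sigma-2\gamma}w^i\bar w^j$ times smooth forms, with $i,j\in\mathbf Z$. Its integral is
therefore meromorphic in $\sigma$, with at most simple poles, all in $\gamma+\mathbf Z$. So at
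$\sigma=0$ the right hand side vanishes if $a>0$, and is regular if $a=0$. In the second case
$1/\Gamma(\sigma-\gamma)$ vanishes at $\sigma=0$. In both cases we may replace $\eta$ by $\eta'$
when computing $Q(u)$.

\smallskip
{\it The case $a>0$.} By (\ref{reduce}), $\eta'$ is a smooth closed form on $Z'$, and $Q(u)$ is a
fixed nonzero multiple of $\int_{Z'}\eta'\wedge\bar\eta'$. The class $[\eta']$ lies in the step
$\mathcal F^{m-p}$ of the Hodge filtration, and transforms like $y^a$ under the covering group. The
corresponding eigenspace of $H^{m-j,j}(Z')$ is the group in Lemma \ref{vanish}
\cite[Lemma 3.16]{EV}. Hence $[\eta']$ has pure type $(m-p,p)$.

The form $\eta'$ restricts to zero on $\{y=0\}$. It also restricts to zero on the preimage of $Y_0$,
near which it is a holomorphic $m$-form. So the products of $[\eta']$ with the pull-backs of
$c_1(\cO(1))$ and $[Y_0]$ vanish. Thus $[\eta']$ is primitive for the pull-back of
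$c_1(\cO(1))-\varepsilon[Y_0]$, which is a K\"ahler class for small $\varepsilon>0$. The
Hodge-Riemann relations give the lemma.

\smallskip
{\it The case $a=0$.} Now $\eta'$ is logarithmic. Its residue $\alpha$ is a smooth closed $n$-form on
$X$, of holomorphic degree at least $n-p$. The residue of $\int_Z\|f\|^{2\sigma}\eta'\wedge\bar\eta'$
at $\sigma=0$ is a fixed nonzero multiple of $\int_X\alpha\wedge\bar\alpha$, and hence so is $Q(u)$.

The class $[\alpha]$ lies in the kernel $W$ of the Gysin map $H^n(X)\to H^{n+2}(Z)$. This kernel
consists of primitive classes for the ample bundle $\cO(X)|_X$. It is also the image of the residue
map from $H^m(Z\setminus X)$. By Lemma \ref{vanish}, $\mathcal F^{m-p+1}H^m(Z\setminus X)=0$.
Morphisms of mixed Hodge structures are strict \cite{Del1}, so $\mathcal F^{n-p+1}W=0$. Hence
$[\alpha]$ is primitive of pure type $(n-p,p)$, and the Hodge-Riemann relations apply again.
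\QED

\subsection{Completion of the proof}

We take Fourier transforms on $\C$ with the kernel $\ee(\lambda u)$. The transform of the distribution
$T_0$ in (\ref{riesz}) is $C_\gamma|\lambda|^{2\gamma}$, where $C_\gamma=\pi/\Gamma(\gamma+1)$. Set
\[
Q_t=T_0*h_*\big(\rho(|x|/t)\,\mu\big).
\]
Its transform is $C_\gamma|\lambda|^{2\gamma}I_t(\lambda h)$. By (\ref{crude}), $Q_t$ converges as
$t\to\infty$ to a tempered distribution $Q_\infty$ with transform $C_\gamma J$.

We claim that $Q_\infty=Q$ on $\C\setminus\Sigma$. There $Q_t(u)$ is the value at $\sigma=0$ of
(\ref{Q}) with the cut-off $\rho(|x|/t)$ inserted. Convergence is clear except near $X\cap\{z=0\}$.
Near this set we can take $w$ and $z$ among the coordinates. The cut-off has the form
$\rho(\chi/(t|z|))$ with $\chi$ smooth and positive. So its derivatives in $w$ and $\bar w$ are bounded
uniformly in $t$, and it equals $1$ for $|z|\geq C/t$. Integrating first in the variables other than
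$w$, and then applying $T_0$, we see that $Q_t(u)\to Q(u)$ locally uniformly. This proves the claim.

By Lemma \ref{sign}, $\kappa Q_\infty\geq0$ off the finite set $\Sigma$. Let $\chi\geq0$ be a test
function on $\C$. For $u_0\in\Sigma$ put $\chi_\delta(u)=\rho(|u-u_0|/\delta)$. By Lemma \ref{decay}, the
transform of $\chi Q_\infty$ is bounded and tends to zero at infinity. The transforms of the
$\chi_\delta$ are bounded in $L^1$ and tend to zero uniformly as $\delta\to0$. So
$\langle Q_\infty,\chi\chi_\delta\rangle\to0$. Removing these terms for each $u_0\in\Sigma$, we find
$\langle\kappa Q_\infty,\chi\rangle\geq0$.

Thus $\kappa Q_\infty$ is a positive measure. Its transform is bounded and continuous, so the measure is
finite and $|J(\lambda)|\le|J(0)|$ for all $\lambda$. Taking $\lambda=1$ proves Theorem \ref{osc}.

\section{Proof of Theorem \ref{MT}}\label{P3}

We first deduce from Theorem \ref{osc} an estimate which is uniform over Hermitian norms on $R_k$.

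\begin{lemma}\label{volume}
Assume that $d<r$ and $0\le b<1$. There is a constant $C_b$ with the following property. If $(g_i)$ is
any basis of $R_k$ such that $N=\sum_i|g_i|^2$ satisfies $N\geq|F|^{2k/d}$ on $\hY$, then
\[
\int_Y|F|^{-2b}\,N^{-(r-bd)/k}\le C_b .
\]
\end{lemma}

\pf{Lemma \ref{volume}}
Let $\nu=F_*(e^{-N}\mu)$. This is a finite measure on $\C$, with Fourier transform
\[
\hat\nu(\lambda)=\int_{\hY}\ee(\lambda F)\,e^{-N}d\mu .
\]
Let $g=\sum_i\xi_ig_i$, where the $\xi_i$ are independent standard complex Gaussian variables. The
expectation of $\ee(g(x))$ is $e^{-N(x)}$. By (\ref{crude}) and dominated convergence,
$\hat\nu(\lambda)$ is the expectation of $I(\lambda F+g)$ for $\lambda\neq0$. Hence (\ref{scale}) and
Theorem \ref{osc} give
\begin{equation}\label{high}
|\hat\nu(\lambda)|\le|I(F)|\,|\lambda|^{-2\gamma}.
\end{equation}

On the other hand $|F|\le N^{d/2k}$. Applying (\ref{polar}) with the metric $k^{-1}\log N$, we obtain
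\begin{equation}\label{low}
|\hat\nu(\lambda)-\hat\nu(0)|\le2|\lambda|\int_{\hY}N^{d/2k}e^{-N}d\mu=C_2|\lambda|\,\hat\nu(0),
\end{equation}
where $C_2=2\,\Gamma(\frac rk+\frac d{2k})/\Gamma(\frac rk)$. Taking $|\lambda|=1/(2C_2)$ in (\ref{high})
and (\ref{low}) gives $\hat\nu(0)\le2(2C_2)^{2\gamma}|I(F)|$.

So the mass of $\nu$ is bounded independently of the basis. Since $\gamma>1$, (\ref{high}) shows that the
$L^1$ norm of $\hat\nu$ is uniformly bounded too. Hence $\nu$ has a uniformly bounded density, and
$\int_\C|u|^{-2b}d\nu$ is uniformly bounded. By (\ref{polar}) again,
\[
\int_\C|u|^{-2b}d\nu=\int_{\hY}|F|^{-2b}e^{-N}d\mu
=\frac1k\,\Gamma\Big(\frac{r-bd}k\Big)\int_Y|F|^{-2b}N^{-(r-bd)/k},
\]
and the lemma follows.
\QED

We now prove Theorem \ref{MT}. By decreasing approximation we may assume that $\phi$ is smooth and
positively curved. Adding a constant, we may assume that $E(\phi)=0$. Let $N$ be the Bergman function of
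the norm (\ref{norm}). By its definition,
\begin{equation}\label{trace}
\int_YN\,|F|^{-2k/d}e^{-r\phi}=\dim R_k .
\end{equation}
By Proposition \ref{bergman}, Lemma \ref{volume} applies to $N$. For $0\le b<1$ put
\[
\tau=\frac{r-bd}{r-bd+k},\qquad c(b)=\frac{kr}{d\,(r-bd+k)} .
\]
Then $\tau r=r-c(b)d$, and
\[
|F|^{-2c(b)}e^{-\tau r\phi}
=\Big(N\,|F|^{-2k/d}e^{-r\phi}\Big)^{\tau}\Big(|F|^{-2b}N^{-(r-bd)/k}\Big)^{1-\tau}.
\]
H\"older's inequality, (\ref{trace}) and Lemma \ref{volume} give
\[
\int_Y|F|^{-2c(b)}e^{-(r-c(b)d)\phi}\le(\dim R_k)^\tau\,C_b^{1-\tau}.
\]
This is (\ref{MTpair}) for $c=c(b)$. As $b\to1$ we have $c(b)\to c_*$. The inequality holds for $c=0$ by
Theorem \ref{known} (i), and the set of $c$ for which it holds is an interval, again by H\"older's
inequality. This proves Theorem \ref{MT}.

\section{Proof of Theorem \ref{pairs}}\label{P2}

We need to know that $D$ has no $\C^*$ symmetry.

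\begin{lemma}\label{nosym}
Suppose that $F_0\in R_d$ has a smooth zero divisor and is invariant under a nontrivial one-parameter
subgroup of $G$. Then $d=2$ and $(Y,H)=(\PP^n,\cO(1))$.
\end{lemma}

\pf{Lemma \ref{nosym}}
Let $V=\bigoplus V_i$ and $\mathfrak g=\bigoplus\mathfrak g_i$ be the weight decompositions. Let $-a<0$ and
$b>0$ be the extreme weights of $V$. The fixed components $Y_+=Y\cap\PP(V_b)$ and $Y_-=Y\cap\PP(V_{-a})$ are
the source and the sink of the action, and are irreducible.

Let $x\in\hY^*\cap V_b$. By invariance and homogeneity, the nonzero covector $dF_0(x)$ vanishes on every
weight space of $T_x\hY\subset V$ except that of weight $-(d-1)b$. So $a\geq(d-1)b$. Similarly
$b\geq(d-1)a$. Hence $d=2$ and $a=b$.

The spaces $W_x=T_x\hY\cap V_{-a}=\mathfrak g_{-2a}\,x$ form a subbundle $W$ of a trivial bundle on $Y_+$.
The bundle $W^*\otimes H$ is ample, and $dF_0$ is a nowhere vanishing section of it. By positivity of Chern
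classes, ${\rm rank}\,W>\dim Y_+$. For $\xi\in\mathfrak g_{-2a}$ we have $\exp(\xi)x=x+\xi x$. So
$\C x+W_x\subset\hY$, and in particular $\PP(W_x)\subset Y_-$. Therefore $\dim Y_-\geq\dim Y_+$. By symmetry
equality holds, and $\PP(W_x)=Y_-$.

Thus each point of $Y_+$ is joined to each point of $Y_-$ by a line in $Y$. This applies to the highest and
lowest weight lines for a suitable Borel subgroup, and that pair has a dense $G$-orbit in $Y\times Y$. So
$Y$ is a linear space.
\QED

Let $v$ be a divisorial valuation. The function $\beta_c(v)$ is affine in $c$, and $\beta_0(v)\geq0$. We
also have $\beta_{c_*}(v)\geq0$. For $d<r$ this follows from Theorem \ref{MT} and Theorem \ref{Kknown} (i),
(ii), by letting $c\to c_*$. For $d\geq r$ we have $\beta_{c_*}(v)=A(v)-\frac rd\,v(F)$, which is
nonnegative because $D$ is smooth. This proves the statements on K-semistability.

Suppose that $\beta_c(v)=0$ for some $0<c<c_*$. Then $\beta_c(v)=0$ for all $c$, so by (\ref{beta}),
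\[
\beta_0(v)=0,\qquad v(F)=d\,S(v).
\]
By Theorem \ref{Kknown} (iii), $v$ is induced by a nontrivial one-parameter subgroup of $G$. The weights of
this subgroup on each $R_j$ have sum zero. Hence $v(F)-dS(v)$ is a positive multiple of the lowest weight
occurring in $F$. That weight is therefore zero, and $F$ converges under the subgroup to an invariant
section $F_0$.

The sections in $R_d$ with singular zero divisor form a hypersurface. Indeed $dH$ generates $2$-jets, so some
section has a nondegenerate singular point, and this is the classical criterion for the dual variety to have
codimension one \cite[Chapter 1]{GKZ}. The equation of this hypersurface is $G$-invariant, since $G$ has no
nontrivial characters. It takes the same nonzero value at $F$ and $F_0$, so $F_0$ has a smooth zero divisor.
By Lemma \ref{nosym}, $D$ is a quadric in $\PP^n$.

In all other cases $\beta_c(v)>0$ for every $v$. Theorem \ref{pairs} now follows from Theorem \ref{Kknown}
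(i) and (iv).

\section{Proof of Theorem \ref{covers}}\label{P1}

Let $\pi:M\to Y$ have degree $q$, and put $c=1-1/q$. Then $-K_M=(r-cd)\,\pi^*H$, so $c<r/d$. If $d\geq r$,
this says that $c<c_*$. If $d<r$, then $c\le1-1/d<c_*$.

If $D$ is a quadric in $\PP^n$, then $M$ is a quadric, which is K\"ahler-Einstein. Otherwise Theorem
\ref{pairs} and Theorem \ref{Kknown} (iv) give a bounded solution of
\[
\omega_\phi^n={\rm const}\cdot|F|^{-2c}e^{-(r-cd)\phi}.
\]
The Jacobian of $\pi$ cancels the pole $|F|^{-2c}$ exactly. So $(r-cd)\,\pi^*\phi$ is a bounded weak
K\"ahler-Einstein metric on $-K_M$, and it is smooth by \cite{BBEGZ}.

On a K\"ahler-Einstein Fano manifold, the flow (\ref{flow}) converges in $C^\infty$ from every initial metric
in the anticanonical class \cite{TZ,CS}. By \cite[Theorems 1 and 3]{PSSW2}, applied with the zero vector
field, the convergence is exponential and the conditions $(A)$ and $(S)$ hold.
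\QED

\section{Further remarks and questions}\label{remarks}

\noindent(1) Let $d<r$. For $v={\rm ord}_D$ we have $S(v)=1/(d(n+1))$. So $(Y,cD)$ is K-unstable when $c$
exceeds
\[
c_{\max}=1-\frac{r-d}{dn},\qquad\hbox{whereas}\qquad c_*=1-\frac{r-d}{d(r-1)} .
\]
The two constants agree exactly when $r=n+1$, so Theorem \ref{pairs} is sharp for $\PP^n$. In that case the
degeneration of $(\PP^n,c_*D)$ to the projective cone over $D$ has zero Futaki invariant. By
\cite[Lemma 3.1]{LWX} and \cite[Proposition 5.3]{LX}, $D$ itself is then K-semistable.

\medskip
\noindent(2) For the other homogeneous spaces our argument does not reach $c_{\max}$, and it does not show
that $D$ is K-semistable. Is every smooth Fano hypersurface of degree $d\geq2$ in $G/P$ K\"ahler-Einstein? The
restriction $d\geq2$ is needed, since some smooth hyperplane sections of Grassmannians have non-reductive
automorphism groups.

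\medskip
\noindent(3) Homogeneity enters the two main estimates in different ways. Theorem \ref{osc} uses only the
facts listed in \S2.1. Proposition \ref{bergman} uses a $\C^*$ action with its source at an arbitrary point.
Is there a substitute for Proposition \ref{bergman} on other K\"ahler-Einstein manifolds, or a version with a
holomorphic vector field which would apply to K\"ahler-Ricci solitons?

\end{document}
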